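# When can the bias of an estimated propensity score be removed? Statistical and computational thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** With $n$ observations and $d$ covariates, inverse propensity weighting under a logistic model is $\sqrt n$-consistent for the average treatment effect when $n\gtrsim d^2$. A bias correction lowers this requirement to $n\gtrsim d^{3/2}$. We determine the best possible requirement when the link has smoothness $s\ge2$ and the outcome regression is unrestricted. There are two answers. The minimax rate is $n^{-1/2}+(d/n)^{(s+1)/2}$, up to logarithms. Under a standard lattice hardness assumption, the best rate attainable in polynomial time is $n^{-1/2}+(d/n)^{s/2}$, up to an arbitrarily small power of $n$. Efficient computation therefore costs exactly one derivative, even though the propensity model is fitted by convex optimization. The barriers $d^2$ and $d^{3/2}$ are the polynomial-time thresholds for $s=2$ and $s=3$, and exhaustive search breaks both. A gap also occurs for the logistic link itself when the target is the matching-weight effect. The lower bounds rest on a reduction that simulates treatments depending on a secret it does not know.

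## 1 Introduction

A common way to analyze an observational study is to model the propensity score [20] and reweight the sample. The appeal of this approach is that it needs no model for the outcomes.

Formally, we observe $n$ i.i.d. copies of $(X,A,Y)$, with covariates $X\in\mathbb R^d$, a binary treatment $A$, and outcome $Y=Y(A)$. The potential outcomes $(Y(0),Y(1))$ are independent of $A$ given $X$. The target is the average treatment effect (ATE) $\tau^*=\mathbb E[Y(1)-Y(0)]$. The propensity score follows the model
$$
\pi^*(x):=\mathbb P(A=1\mid X=x)=F(\langle x,\beta^*\rangle), \tag{1}
$$
with a known link $F$ and an unknown vector $\beta^*$. An oracle who knows $\beta^*$ attains the rate $n^{-1/2}$ in any dimension by inverse propensity weighting (IPW). For fixed $d$, weighting by the estimated score does even better than this oracle [19, 18, 9].

Su, Mou, Ding and Wainwright [22] asked how long this advantage survives as $d$ grows. For the logistic link, they showed that plug-in IPW needs $n\gtrsim d^2$ and that a bias correction works for $n\gtrsim d^{3/2}$. They posed the optimal threshold as an open problem and conjectured that it is nearly linear for that link. Lin et al. [16] reached $d^{3/2}$ with the jackknife, for general estimating equations with three derivatives. Chen, Liu and Mukherjee [4] treat $d\asymp n$ using an outcome model and structured covariates.

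Corrections of higher order are available for many functionals [17, 12, 3]. For a known $s$-smooth functional of a Gaussian mean, the minimax rate is $n^{-1/2}+(d/n)^{s/2}$ [13], so one might expect the same rate under model (1). This paper addresses two questions.

- How large must $n$ be for $\sqrt n$-consistent estimation of the ATE, without a model for the outcomes?
- Can an efficient algorithm succeed at that sample size?

We answer the first question for links of finite smoothness, and we show that the answer to the second is no. The expected rate is not minimax, since it can be improved by a factor $\sqrt{d/n}$. It is, however, the best rate attainable in polynomial time, provided that the continuous learning with errors problem [2] is hard. The sample sizes needed for $\sqrt n$-consistency are as follows.

| Link | Polynomial time | Unlimited time |
|---|---|---|
| Laplace distribution function ($s=2$) | $d^2$ | $d^{3/2}$ |
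| Cubic spline ($s=3$) | $d^{3/2}$ | $d^{4/3}$ |
| Smoothness exactly $s$ | $d^{s/(s-1)}$ | $d^{(s+1)/s}$ |

Above each threshold, our estimators retain the variance advantage over oracle IPW. The computational lower bound covers every polynomial-time estimator, and it holds with essentially Gaussian covariates and bounded outcomes. We know of no earlier separation of this kind for the ATE. The structure-agnostic lower bounds of [1, 11] restrict what an estimator knows about the nuisance functions, whereas our estimators know the parametric model exactly.

Section 2 gives the assumptions, Section 3 the results, and Section 4 some open questions. The main proofs are in Section 5, and the auxiliary lemmas are proved in the appendix.

## 2 Background and set-up

### 2.1 Weighting with a general link

Write $\mu_a(x)=\mathbb E[Y(a)\mid X=x]$ and
$$
G(a,p)=\frac ap-\frac{1-a}{1-p},\qquad w=\pi^*(1-\pi^*),\qquad h^*=\frac{\mu_1}{\pi^*}+\frac{\mu_0}{1-\pi^*}.
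$$
For any function $h$, the variable
$$
\psi_h=Y\,G(A,\pi^*(X))-h(X)\{A-\pi^*(X)\}-\tau^*
$$
has mean zero. Since $\mathbb E[\psi_{h^*}\mid X,A]=\mu_1(X)-\mu_0(X)-\tau^*$, we have
$$
\mathbb E[\psi_{h^*}(A-\pi^*)\mid X]=0,\qquad \mathbb E\psi_h^2=v_*^2+\mathbb E[w(h-h^*)^2], \tag{2}
$$
where $v_*^2=\mathbb E\psi_{h^*}^2$ is Hahn's efficiency bound [7].

Oracle IPW corresponds to $h=0$. Put $z(x)=F'(\langle x,\beta^*\rangle)x$, let $\bar h=\langle\eta^*,z\rangle/w$ minimize $\mathbb E\psi_h^2$ among functions of this form, and set $\bar v^2=\mathbb E\psi_{\bar h}^2$. This is the classical variance of IPW with an estimated score (see [22, Proposition 1] for the logistic case). It never exceeds the oracle variance.

### 2.2 Assumptions

Fix $\nu\ge2$, $\gamma\in(0,1/2]$ and $\pi_{\min}\in(0,1/2)$. The tail and overlap conditions follow [22].

**(TC)** For all unit vectors $v$ and all $p\ge1$, we have $\|\langle v,X\rangle\|_{L^p}\le\nu\sqrt p$ and $\|Y(a)\|_{L^p}\le\sqrt p$. Also, $\mathbb E[XX^\top]\succeq\gamma I$.

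**(SO)** Almost surely, $\pi_{\min}\le\pi^*(X)\le1-\pi_{\min}$.

Let $\mathcal M$ be the set of all unconfounded laws satisfying (1), (TC) and (SO). For a real number $s\ge2$, put $m=\lceil s\rceil-1$.

**(LNK)** The set $\mathcal J=F^{-1}([\pi_{\min},1-\pi_{\min}])$ is a compact interval. On $\mathcal J$, the link has $m$ derivatives, $F'>0$, and $F^{(m)}$ is Hölder with exponent $s-m$.

The values of $F$ outside $\mathcal J$ do not affect $\mathcal M$. We redefine them, allowing values outside $[0,1]$, so that on all of $\mathbb R$ the derivatives $F',\dots,F^{(m)}$ are bounded, $F'$ is bounded away from zero, and the Hölder condition holds.

The lower bounds for the ATE require that the smoothness is exactly $s$.

**(CUSP)** There are an interior point $u_0$ of $\mathcal J$, a polynomial $P$ and a number $b\neq0$ such that $F(u_0+u)=P(u)+b\,u_+^s+O(|u|^{s+1})$ as $u\to0$.

The Laplace distribution function satisfies both conditions with $s=2$. A cubic spline with positive derivative and a genuine knot inside $\mathcal J$ satisfies them with $s=3$. For any $s\ge 2$ and any $c>0$, so does the perturbed logistic link with log-odds $u+c\,u_+^s$.

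Our hardness assumption concerns continuous learning with errors.

**(CLWE)** Let $\xi$ be uniform on the unit sphere of $\mathbb R^\kappa$. Given $\xi$, draw polynomially many independent pairs $(x,\vartheta)$ with
$$
x\sim\mathcal N(0,I_\kappa),\qquad \vartheta=6\sqrt\kappa\,\langle\xi,x\rangle+e \pmod{2\pi},\qquad e\sim\mathcal N(0,1).
$$
Every polynomial-size randomized circuit has advantage $o(1)$, as $\kappa\to\infty$, in distinguishing these from pairs in which $\vartheta$ is uniform and independent of $x$.

Bruna, Regev, Song and Tang [2] proved that an efficient distinguisher would give an efficient quantum algorithm approximating the worst-case lattice problems GapSVP and SIVP within polynomial factors. In their normalization, our frequency is $6\sqrt{\kappa/(2\pi)}\ge2\sqrt\kappa$ and our noise width is $(2\pi)^{-1/2}$. See [6] for the connection with ordinary learning with errors.

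**Conventions.** Throughout, $d\le\lceil n^\alpha\rceil$ for a fixed $\alpha\in(0,1)$, and $\ell=\log n$. Constants $c,C>0$ do not depend on $n$ or $d$, and stochastic orders are uniform over $\mathcal M$. Polynomial-time estimators read polynomially many bits of each number, and $F$ and its derivatives are taken to be efficiently computable. We describe algorithms in exact arithmetic. Running our reduction with polynomially many extra bits changes its rounded output with probability $o(1)$.

## 3 Main results

We first construct the two estimators and then show that each is optimal in its class.

### 3.1 Debiasing in polynomial time

Choose an integer $N\in[n/\ell,n/4]$ and put $r=\sqrt{d/N}$. Split the sample into folds $I_1,I_2,I_3$ of size $N$ and a remaining fold $I$. Let $\widehat{\mathbb E}_1,\widehat{\mathbb E}_2,\widehat{\mathbb E}$ denote averages over $I_1,I_2,I$.

**Stage I.** Let $\hat\beta$ solve $\widehat{\mathbb E}_1[X\{A-F(\langle X,\hat\beta\rangle)\}]=0$, which is the optimality condition of a convex program. Put $\hat u(x)=\langle x,\hat\beta\rangle$, and let $\hat\pi$ be $F(\hat u)$ clipped to $[\pi_{\min}/2,1-\pi_{\min}/2]$. Define
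$$
\hat w=\hat\pi(1-\hat\pi),\qquad \hat z(x)=F'(\hat u(x))\,x,\qquad \hat J=\widehat{\mathbb E}_2[F'(\hat u)XX^\top],\qquad V=Y\Big\{\frac A{\hat\pi^2}+\frac{1-A}{(1-\hat\pi)^2}\Big\}.
$$
Let $\hat h=\langle\hat\eta,\hat z\rangle/\hat w$, where $\hat\eta$ solves $\widehat{\mathbb E}_2[(V-\hat h)\hat z]=0$. Finally, split the link into a Taylor polynomial and a remainder:
$$
T(x,t)=\sum_{k=0}^m\frac{F^{(k)}(\hat u(x))}{k!}\,t^k,\qquad R(x,t)=F(\hat u(x)+t)-T(x,t).
$$

**Stage II.** For a polynomial $q(t)=\sum_{k\le K}c_kt^k$ and vectors $\Delta_1,\dots,\Delta_K$, write
$$
q\{x;\Delta_{1:K}\}=\sum_{k\le K}c_k\prod_{l=1}^k\langle x,\Delta_l\rangle .
$$
If the vectors are independent with common mean $\bar\delta$, this is unbiased for $q(\langle x,\bar\delta\rangle)$.

We estimate $\beta^*-\hat\beta$ by recursively defined *replicates*. A replicate of level $0$ is the zero vector. A replicate of level $j+1$ is built from $m$ replicates of level $j$ and a fresh batch $\mathcal B\subset I_3$:
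$$
\Delta=\Delta_1+\hat J^{-1}\frac1{|\mathcal B|}\sum_{i\in\mathcal B}X_i\big(A_i-T_i\{X_i;\Delta_{1:m}\}\big),\qquad T_i=T(X_i,\cdot). \tag{3}
$$
Build $K=m(m+1)$ replicates of level $m$, never reusing a batch or a replicate. The number of batches depends only on $s$, so each can have size at least $cN$.

**Stage III.** For $i\in I$, let $G_i$ be the Taylor polynomial of degree $m+1$ of $G(A_i,\cdot)$ at $\hat\pi(X_i)$. Given $h=(h_i)_{i\in I}$, set
$$
q_i(t)=Y_i\,G_i(T_i(t))-h_i\{A_i-T_i(t)\},\qquad \hat\tau(h)=\frac1{|I|}\sum_{i\in I}q_i\{X_i;\Delta_{1:K}\}.
$$
Our first estimator is $\hat\tau^{\rm POL}=\hat\tau(\hat h)$. Beyond computing $\hat\beta$, it uses $O(nd^2)$ arithmetic operations.

**Theorem 1.** *Under (LNK),*
$$
\hat\tau^{\rm POL}-\tau^*=\widehat{\mathbb E}\psi_{\bar h}+O_P\big(r^s+r\ell/\sqrt N\big).
$$
*With $N=\lfloor n/4\rfloor$, the error is therefore $O_P(n^{-1/2}+(d/n)^{s/2})$. If $d=o(n^{1-1/s})$, $\liminf\bar v>0$, and $N/n\to0$ slowly enough, then $\sqrt n(\hat\tau^{\rm POL}-\tau^*)/\bar v$ converges in law to $\mathcal N(0,1)$.*

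The proof is in Section 5.2. Evaluating a Taylor polynomial at independent estimates is a known device [12, 3], related to higher-order influence functions [17]. The cases $s=2$ and $s=3$ give the two exponents of [22]. For the logistic and probit links every $s$ is allowed, so the theorem covers every $\alpha<1$.

### 3.2 Gaining one derivative by exhaustive search

The term $r^s$ comes from the correlation between $V-h$ and the remainder $R(X,\langle X,\beta^*-\hat\beta\rangle)$. We do not know this remainder, but we can make the correlation small for all of its plausible values at once.

Let $[y]$ denote $y$ clipped to $[-1,1]$. Let $\mathcal F$ consist of the functions
$$
x\mapsto\langle v,\hat z(x)\rangle\qquad\text{and}\qquad x\mapsto(r\ell)^{-s}R\big(x,\,r\ell\,[\langle v,x\rangle]\big),\qquad \|v\|\le1 .
$$
For $h\in\mathbb R^I$, define
$$
D(h)=\sup_{f\in\mathcal F}\big|\widehat{\mathbb E}_2[Vf]-\widehat{\mathbb E}[hf]\big|,\qquad
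\tilde h=\arg\min_h\Big\{\widehat{\mathbb E}[\hat w(h-\hat h)^2]+\frac{D(h)}{r\ell}\Big\}. \tag{4}
$$
Our second estimator is $\hat\tau^{\rm EXH}=\hat\tau(\tilde h)$.

**Theorem 2.** *Under (LNK) and with $N=\lfloor n/4\rfloor$,*
$$
\hat\tau^{\rm EXH}-\tau^*=O_P\big(n^{-1/2}+(d/n)^{(s+1)/2}\,\ell^{\,s+1}\big).
$$
*If $\alpha<1-1/(s+1)$ and $N=\lceil n/\ell\rceil$, then $\sqrt n(\hat\tau^{\rm EXH}-\tau^*)=W_n+o_P(1)$, where $\mathbb EW_n=0$ and $\mathbb EW_n^2\le\bar v^2+o(1)$.*

The proof is in Section 5.3. Choosing an augmentation by balancing follows Wang and Shah [25], and is related to minimax balancing [10] and multiaccuracy [8]. What gains the extra derivative is balancing the Taylor *remainders* of a higher-order correction. Program (4) is convex in $h$, but evaluating $D(h)$ requires maximizing a non-concave function over a $d$-dimensional ball. The next result shows that no efficient substitute exists.

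### 3.3 Statistical and computational lower bounds

**Theorem 3.** *Assume (LNK) and (CUSP), and let $d=\lceil n^\alpha\rceil$.*

*(a) There is $c>0$ such that every estimator satisfies*
$$
\liminf_{n\to\infty}\ \sup_{\mathcal M}\ \mathbb P\Big(|\hat\tau-\tau^*|\ge c\big\{n^{-1/2}+(d/n)^{(s+1)/2}\ell^{-3s-1}\big\}\Big)\ge\frac13 .
$$

*(b) Under (CLWE), for every $\zeta>0$, every polynomial-time estimator satisfies*
$$
\liminf_{n\to\infty}\ \sup_{\mathcal M}\ \mathbb P\Big(|\hat\tau-\tau^*|\ge n^{-\zeta}(d/n)^{s/2}\Big)\ge\frac13 .
$$

The proof is in Sections 5.4 and 5.5. Comparing exponents in the three theorems gives the thresholds.

**Corollary 1.** *Assume (LNK), (CUSP) and (CLWE), and let $d=\lceil n^\alpha\rceil$. Then $\sqrt n$-consistent estimation of the ATE, uniformly over $\mathcal M$, is*

1. *possible in polynomial time if $\alpha<1-1/s$;*
2. *possible, but not in polynomial time, if $1-1/s<\alpha<1-1/(s+1)$;*
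3. *impossible if $\alpha>1-1/(s+1)$.*

The difficulty does not lie in fitting the propensity score, since Stage I already estimates $\beta^*$ at the usual rate $\sqrt{d/n}$. Nor does it lie in the covariate distribution. In the hard instances, the covariates are an intercept and standard Gaussians, apart from a truncation of exponentially small probability. The hardness comes from an oscillation in the outcome regression that correlates with the cusp of the link but looks like noise to every efficient algorithm.

The case $s=3$ bears directly on [22, 16]. Under (CLWE), no efficient method that relies on only three derivatives of the link can improve their exponent $3/2$, even for links arbitrarily close to the logistic one.

Hiding a periodic signal with (CLWE), and correlating it with a kink or a jump, are ideas from learning theory [21, 5, 23]. The new obstacle here is that the treatments depend on the hidden direction *non-periodically* and reveal information about it. Our reduction has to generate them without knowing that direction.

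### 3.4 A gap for the logistic link

The lack of smoothness can also come from the estimand. The matching-weight effect of Li and Greene [15], the weighting analogue of pair matching, is
$$
\tau^{\rm M}=\frac{\mathbb E[\min(\pi^*,1-\pi^*)\{Y(1)-Y(0)\}]}{\mathbb E[\min(\pi^*,1-\pi^*)]}.
$$

**Theorem 4.** *Let $F$ be the logistic link and $d=\lceil n^\alpha\rceil$.*

*(a) A plug-in estimator of $\tau^{\rm M}$ has error $O_P(\sqrt{d/n})$.*

*(b) There is an estimator of $\tau^{\rm M}$ with error $O_P\big(\ell\,\{d/n+d^{1/4}n^{-1/2}\}\big)$.*

*(c) Under (CLWE), for every $\zeta>0$, every polynomial-time estimator satisfies*
$$
\liminf_{n\to\infty}\ \sup_{\mathcal M}\ \mathbb P\big(|\hat\tau-\tau^{\rm M}|\ge n^{-\zeta}\sqrt{d/n}\big)\ge\frac13 .
$$

The proof is in Section 5.6. Thus, in the model of [22] itself and for every $\alpha\in(0,1)$, the plug-in rate for this estimand can be improved by a power of $n$, but not by any efficient debiasing method.

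## 4 Discussion

For links of finite smoothness, the statistical and polynomial-time thresholds for the ATE differ by exactly one derivative. The computational lower bounds are conditional on (CLWE), and all other bounds are unconditional. Several questions lie outside our results.

- First, we have not treated $1\le s<2$, which includes clipped links. Our reduction supplies the nonlinear part of the link by learning the index exactly for a few units. For $s<2$, a sharp bound by this route would need more than $d$ such units, which would reveal the secret.
- Second, our constants grow with $s$, and we assume $\alpha<1$. We therefore do not address the regime $d=n^{1-o(1)}$ of the conjecture in [22] for the logistic ATE.
- Third, it would be useful to know the trade-off between running time and error in the intermediate regime, and the corresponding gaps for trimmed effects.

## 5 Proofs of the main results

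### 5.1 A common expansion

We use three consequences of (TC). First, $\|\mathbb E[BX]\|\le C\|B\|_{L^2}$ for any scalar variable $B$. Second, $\|X\|/\sqrt d$ is sub-Gaussian, by Minkowski's inequality. Third, for a fixed bounded weight $\chi\ge0$, an average of $\chi(X)XX^\top$ over at least $N$ observations is within $O_P(r)$ of its mean in operator norm [24, Remark 5.40]. Condition (LNK) gives $|R(x,t)|\le C|t|^s$ and $|\partial_tR(x,t)|\le C|t|^{s-1}$, and it makes $F'$ Lipschitz.

Put $\delta=\beta^*-\hat\beta$. Since $F'\ge c$,
$$
c\,\widehat{\mathbb E}_1\langle X,\delta\rangle^2\le\widehat{\mathbb E}_1\big[\{\pi^*-F(\hat u)\}\langle X,\delta\rangle\big]=\big\langle\widehat{\mathbb E}_1[(\pi^*-A)X],\,\delta\big\rangle .
$$
The last average has norm $O_P(r)$, so $\|\delta\|=O_P(r)$. Also $\|\hat J-J\|_{\rm op}=O_P(r)$, where $J=\mathbb E[F'(\hat u)XX^\top]\succeq cI$. Here and below, population expectations hold fitted quantities fixed.

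To prove statements about stochastic orders, we may assume that both norms are at most $Cr$, since this has probability arbitrarily close to one for large $C$. Note also that $|\hat\pi-\pi^*|\le C|\langle X,\delta\rangle|$, and hence
$$
\big\|\mathbb E[V\mid X]-h^*\big\|_{L^2}\le Cr. \tag{5}
$$

The following two lemmas are proved in Appendices A.1 and A.2.

**Lemma 1.** *Fix $k\ge1$. Let $\Delta_1,\dots,\Delta_k$ be i.i.d. with covariance at most $(C/N)I$, and put $\rho(x)^2=\mathbb E\langle x,\Delta_1\rangle^2$. For any law $Q$ of a pair $(B,X)$ with $\mathbb E_Q[XX^\top]\preceq CI$,*
$$
\operatorname{var}\Big(\mathbb E_Q\Big[B\prod_{l\le k}\langle X,\Delta_l\rangle\Big]\Big)\le\frac{C'}N\,\mathbb E_Q\big[B^2\rho(X)^{2k-2}\big].
$$

**Lemma 2.** *Given $I_1$ and $I_2$, a replicate of level $j\le m$ has covariance at most $(C/N)I$. Its mean $\delta_j$ satisfies $\|\delta_j-\delta\|\le C(r^{j+1}+r^s)$.*

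For $i\in I$, write $t_i=\langle X_i,\delta\rangle$ and $R_i=R(X_i,t_i)$.

**Proposition 1.** *Suppose $h$ depends only on $I_1$, $I_2$ and the covariates in $I$, and that $\widehat{\mathbb E}h^2=O_P(1)$. Put $\Gamma=\|\widehat{\mathbb E}[(V-h)\hat z]\|$. Then*
$$
\hat\tau(h)-\tau^*=\widehat{\mathbb E}\psi_h+\widehat{\mathbb E}[(V-h)R]+O_P\Big(\Gamma\,(N^{-1/2}+r^s)+r\sqrt{\ell/N}+r^{s+1}\Big).
$$

*Proof.* Put $\bar t_i=\langle X_i,\delta_m\rangle$. By Lemma 2, $\|\delta_m-\delta\|\le Cr^s$, and replicates of level $m$ have $\rho(X_i)^2\le\bar t_i^{\,2}+C\|X_i\|^2/N$. Sub-Gaussian tails give
$$
\max_{i\in I}\big\{|t_i|+|\bar t_i|+\rho(X_i)\big\}=O_P(r\sqrt\ell)=o_P(1). \tag{6}
$$
In particular, with probability tending to one, $\hat\pi(X_i)=F(\hat u(X_i))$ for all $i\in I$. Write $q_i(t)=\sum_kc_{ik}t^k$. Since $V=-Y\,\partial_pG(A,\hat\pi)$, we then have
$$
c_{i1}X_i=(h_i-V_i)\hat z(X_i),\qquad |c_{ik}|\le C(|Y_i|+|h_i|).
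$$
We make three approximations.

First, given all the data outside $I_3$, the estimator has mean $\widehat{\mathbb E}\,q_i(\bar t_i)$. Its term of degree one has variance at most $C\Gamma^2/N$. Apply Lemma 1 to the empirical law on $I$ and use (6). This shows that each term of higher degree has conditional variance $O_P(r^2\ell/N)$.

Second, replace $\bar t_i$ by $t_i$. The term of degree one changes by at most $C\Gamma r^s$. By (6) and the Cauchy–Schwarz inequality, each higher term changes by at most
$$
C\,\widehat{\mathbb E}\big[|c_{ik}|\,|\bar t_i-t_i|\,(|\bar t_i|+|t_i|)\big]=O_P(r^{s+1}).
$$

Third, $T_i(t_i)=\pi^*(X_i)-R_i$. Both this number and $\pi^*(X_i)$ lie within $C|t_i|$ of $\hat\pi(X_i)$. Since $m+2\ge s+1$, Taylor's theorem gives
$$
G_i(T_i(t_i))=G(A_i,\pi^*(X_i))-\partial_pG(A_i,\hat\pi(X_i))\,R_i+O(|t_i|^{s+1}).
$$
Therefore $q_i(t_i)=\tau^*+\psi_{h,i}+(V_i-h_i)R_i+O(|Y_i||t_i|^{s+1})$. The last term averages to $O_P(r^{s+1})$. ∎

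### 5.2 Proof of Theorem 1

Consider the averages of $\hat z\hat z^\top/\hat w$ and $V\hat z$ over either $I_2$ or $I$. They are within $O_P(r)$ of their expectations, by covariance concentration and by the bound $\mathbb E\|V\hat z\|^2\le Cd$, respectively. By Lipschitz continuity and (5), these expectations are within $Cr$ of $\mathbb E[zz^\top/w]\succeq cI$ and $\mathbb E[h^*z]$.

Since $\eta^*=\mathbb E[zz^\top/w]^{-1}\mathbb E[h^*z]$ has bounded norm, it follows that for $h=\hat h$,
$$
\|\hat\eta-\eta^*\|=O_P(r),\qquad \Gamma=O_P(r),\qquad \widehat{\mathbb E}(\hat h-\bar h)^2=O_P(r^2). \tag{7}
$$
The Cauchy–Schwarz inequality gives $\widehat{\mathbb E}[(V-\hat h)R]=O_P(r^s)$. Moreover, $\widehat{\mathbb E}[\psi_{\hat h}-\psi_{\bar h}]$ is an average of conditionally independent centered terms, so it is $O_P(r/\sqrt n)$ by (7). Proposition 1 now gives the expansion.

If $d=o(n^{1-1/s})$ and $N/n\to0$ slowly enough, the remainder is $o_P(n^{-1/2})$ and $|I|/n\to1$. The variable $\psi_{\bar h}$ has a bounded third moment, so Lyapunov's theorem applies. ∎

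### 5.3 Proof of Theorem 2

Each of the two families in $\mathcal F$ has the form $\{x\mapsto\phi_x(\langle v,x\rangle):\|v\|\le1\}$, where $\phi_x$ is $C$-Lipschitz and $\phi_x(0)=0$. Let $B$ be $V$ or $h^*(X)$. Apply symmetrization and the contraction inequality [14, Theorem 4.12] to the $C$-Lipschitz maps $y\mapsto B_i\phi_{X_i}(y/B_i)$, omitting terms with $B_i=0$. With independent random signs $\epsilon_i$, this gives
$$
\mathbb E\sup_{f\in\mathcal F}\big|\widehat{\mathbb E}[Bf]-\mathbb E[Bf]\big|\le C\,\mathbb E\big\|\widehat{\mathbb E}[\epsilon BX]\big\|\le Cr. \tag{8}
$$
The same bound holds on $I_2$. Together with (5), it shows that $D(h^*)$ and $D(V)$ are $O_P(r)$, where both arguments are evaluated on $I$.

Comparing the objective in (4) at $\tilde h$ and at $h^*$ gives $\widehat{\mathbb E}\tilde h^2=O_P(1)$ and $D(\tilde h)=O_P(r\ell)$. Hence
$$
\sup_{f\in\mathcal F}\big|\widehat{\mathbb E}[(V-\tilde h)f]\big|\le D(V)+D(\tilde h)=O_P(r\ell).
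$$
The first family gives $\Gamma=O_P(r\ell)$. In the second family, take $v=\delta/(r\ell)$. By (6), with probability tending to one, $\|v\|\le1$ and no clipping occurs on $I$. Thus $\widehat{\mathbb E}[(V-\tilde h)R]=O_P((r\ell)^{s+1})$, and Proposition 1 yields
$$
\hat\tau^{\rm EXH}-\tau^*=\widehat{\mathbb E}\psi_{h^*}+\widehat{\mathbb E}[(h^*-\tilde h)(A-\pi^*)]+O_P\big((r\ell)^{s+1}+r\ell/\sqrt N\big). \tag{9}
$$

The objective in (4) is nonnegative and is the sum of a quadratic and a convex function. Its strong convexity, together with (2) and (7), gives
$$
\widehat{\mathbb E}[\hat w(h^*-\tilde h)^2]\le\widehat{\mathbb E}[\hat w(h^*-\hat h)^2]+\frac{D(h^*)}{r\ell}=\bar v^2-v_*^2+o_P(1).
$$
By (6), we may replace $\hat w$ by $w$ on the left. So for some deterministic $e_n\to0$, the event
$$
\mathcal E=\big\{\widehat{\mathbb E}[w(h^*-\tilde h)^2]\le\bar v^2-v_*^2+e_n\big\}
$$
has probability tending to one.

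Both $\mathcal E$ and $\tilde h$ are determined by $I_1$, $I_2$ and the covariates in $I$. Given these, the second average in (9), multiplied by $\mathbf 1_{\mathcal E}$, is centered and has variance at most $(\bar v^2-v_*^2+e_n)/|I|$. By (2), it is uncorrelated with the first average. Their sum is therefore centered, with variance at most $(\bar v^2+e_n)/|I|$. Both claims now follow from (9). ∎

### 5.4 The reduction

This subsection uses only (LNK). Fix an interior point $u_0$ of $\mathcal J$ and a number $u_1>0$ with $[u_0-u_1,u_0+u_1]\subset\mathcal J$. Write
$$
f(u)=F(u_0+u)=f_0+f_1u+e(u),\qquad |e(u)|\le Cu^2,\qquad f_0\in(\pi_{\min},1-\pi_{\min}).
$$
Let $d=\lceil n^\alpha\rceil$. Given a frequency $\lambda>0$ and a phase $\varphi$, put
$$
d'=d-1,\qquad \varepsilon=\ell^{-2}\sqrt{d'/n},\qquad \varrho=\frac{d'}{4n},\qquad \omega=\frac{2\lambda}\varepsilon .
$$

For $\theta\in\mathbb R^{d'}$ and an amplitude $a\in[0,1]$, define a law $P_{\theta,a}$ as follows. Let $X=(1,Z)$, where $Z$ is standard Gaussian conditioned on $|\langle Z,\theta\rangle|\le u_1$. Let $\beta^*=(u_0,\theta)$ and $Y(0)=0$. With $u=\langle Z,\theta\rangle$, let $Y(1)\in\{-1,1\}$ have conditional mean
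$$
\mu_1(X)=a(1-\varrho)\pi_{\min}\,\frac{\cos(\omega u+\varphi)}{f(u)}. \tag{10}
$$
For large $n$, this law belongs to $\mathcal M$ whenever $\theta$ lies in $\Theta=\{\theta:\varepsilon/2\le\|\theta\|\le2\varepsilon\}$.

Call $(x,\vartheta)$ a *phase sample* with amplitude $a$ and unit direction $\xi\in\mathbb R^\kappa$ if
$$
x\sim\mathcal N(0,I_\kappa),\qquad \mathbb E[e^{\mathrm i\vartheta}\mid x]=a\,e^{\mathrm i\lambda\langle\xi,x\rangle}.
$$

**Proposition 2.** *Let $\kappa\le d'/4$. There is a randomized polynomial-time map, not depending on $(a,\xi)$, that turns $n$ independent phase samples into a data set $(X_i,A_i,Y_i)_{i\le n}$. Uniformly in $(a,\xi)$, the law of the output is within $o(1)$ in total variation of a mixture of the laws $P_{\theta,a}^{\otimes n}$, $\theta\in\Theta$.*

The idea is that the treatments can be generated from a noisy copy of $\theta$ and fewer than $d'/2$ exact linear measurements of it. Given this information, a Gaussian $\theta$ is still isotropic on a large subspace, and the secret can be placed there.

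*Proof.* The map has four steps.

*Step 1: side information.* Include each $i\le n$ in a set $S$ independently with probability $\varrho$, and abort if $|S|>d'/2$. Draw $Z_i\sim\mathcal N(0,I_{d'})$ for $i\in S$. Let $\mathcal V$ be the orthogonal complement of their span, and put $d''=\dim\mathcal V$. Draw a decoy $\theta'\sim\mathcal N(0,I_{d'}/(n\ell^4))$, and record
$$
H=\theta'+\mathcal N\big(0,I_{d'}/(9n\ell^2)\big),\qquad u_i=\langle Z_i,\theta'\rangle\quad(i\in S).
$$
Let $\mathcal R=(S,H,(Z_i,u_i)_{i\in S})$, and let $\Pi_{\mathcal V}$ be the projection onto $\mathcal V$. Given $\mathcal R$, the decoy has law
$$
\mathcal N(\bar\theta,\sigma^2\Pi_{\mathcal V}),\qquad \sigma^{-2}=n\ell^4+9n\ell^2, \tag{11}
$$
where $\bar\theta$ is computable from $\mathcal R$. Discard $\theta'$.

*Step 2: embedding the input.* Draw $L\ge0$ with $L^2\sim\omega^2\sigma^2\chi^2_{d''}$, and abort if $L<\lambda$. Draw a Haar-distributed isometry $O:\mathbb R^{d''}\to\mathcal V$. For each $i\notin S$, pad $x_i$ with independent standard Gaussians to get $\tilde x_i\in\mathbb R^{d''}$. Let $Z_i$ be $O\tilde x_i$ plus an independent standard Gaussian vector in $\mathcal V^\perp$. Shift the phase to
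$$
\vartheta_i'=\vartheta_i+\omega\langle Z_i,\bar\theta\rangle+\sqrt{L^2-\lambda^2}\;\tilde x_{i,\kappa+1}.
$$

*Step 3: noisy indices.* Let $\mathbf Z$ have rows $Z_1,\dots,Z_n$, and abort if $\|\mathbf Z\|_{\rm op}>3\sqrt n$. Draw
$$
U\sim\mathcal N\Big(\mathbf ZH,\ \ell^{-2}\big\{I_n-\mathbf Z\mathbf Z^\top/(9n)\big\}\Big).
$$

*Step 4: treatments and outcomes.* Put
$$
p_i^0=f_0+f_1U_i+\mathbf 1_{\{i\in S\}}\frac{e(u_i)}\varrho,\qquad y_i=\mathbf 1_{\{i\notin S\}}\,\pi_{\min}\cos(\vartheta_i'+\varphi),
$$
and let $p_i$ be $p_i^0$ clipped to $[\pi_{\min},1]$. Output $X_i=(1,Z_i)$. Independently over $i$, let $(A_i,Y_i)$ equal $(0,0)$ with probability $1-p_i$, and $(1,\pm1)$ with probability $(p_i\pm y_i)/2$.

We now identify the law of the output. In probability, $|S|/d'\to1/4$, $L^2/\lambda^2\to3$ and $\|\mathbf Z\|_{\rm op}/\sqrt n\to1$. Aborts thus have probability $o(1)$, and the distributional identities below hold up to this error in total variation.

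For the analysis only, define
$$
\theta=\bar\theta+\omega^{-1}O\big(\lambda\xi,\ \sqrt{L^2-\lambda^2},\ 0,\dots,0\big).
$$
Given $(\mathcal R,L)$, the vector $\omega(\theta-\bar\theta)$ is uniform on the sphere of radius $L$ in $\mathcal V$. So given $\mathcal R$, the vector $\theta$ has law (11), just as the decoy does. Given $(\mathcal R,L,O)$, the vectors $(Z_i)_{i\notin S}$ are i.i.d. standard Gaussian. It follows that

- the variables $\theta$, $S$, $\mathbf Z$ and $H-\theta$ are independent;
- $\theta\sim\mathcal N(0,\varepsilon^2I_{d'}/d')$ and $H-\theta\sim\mathcal N(0,I_{d'}/(9n\ell^2))$;
- $u_i=\langle Z_i,\theta\rangle$ for $i\in S$.

From now on, write $u_i=\langle Z_i,\theta\rangle$ for all $i$.

For $i\notin S$, the construction gives $\vartheta'_i-\omega u_i=\vartheta_i-\lambda\langle\xi,x_i\rangle$. Given the $x_i$ and all the randomness of Steps 1–3, the $y_i$ are therefore independent, with means
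$$
\mathbf 1_{\{i\notin S\}}\,a\,\pi_{\min}\cos(\omega u_i+\varphi).
$$
The output probabilities are affine in $y_i$, so replacing each $y_i$ by this mean does not change the law of the output.

Next, condition only on $(\theta,\mathbf Z)$. The term $\mathbf Z(H-\theta)$ supplies exactly the covariance removed in Step 3. Hence $U\sim\mathcal N(\mathbf Z\theta,\ell^{-2}I_n)$, independently of $S$. The pairs $(A_i,Y_i)$ are thus conditionally independent, and
$$
\mathbb E[Y_i\mid\theta,\mathbf Z]=a(1-\varrho)\pi_{\min}\cos(\omega u_i+\varphi),\qquad \mathbb E[p_i^0\mid\theta,\mathbf Z]=f(u_i).
$$
These are the conditional means of $Y$ and $A$ under $P_{\theta,a}$, and they determine the three-point law of the pair.

It remains to bound the effects of clipping and truncation. With probability $1-o(1)$, we have $\theta\in\Theta$ and $\max_i|u_i|\le\varepsilon\ell$. Then $|e(u_i)|/\varrho\le C\ell^{-2}$, so clipping requires $|U_i|>c$. Consequently,
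$$
\big|\mathbb E[p_i-p_i^0\mid\theta,\mathbf Z]\big|\le Ce^{-c\ell^2}=o(1/n).
$$
Summing over $i$ gives an error of $o(1)$ in total variation. Conditioning each $Z_i$ on $|u_i|\le u_1$ also costs $o(1)$, because $\varepsilon\ell\to0$. ∎

### 5.5 Proof of Theorem 3

The next lemma, proved in Appendix A.3, measures the correlation between an oscillation and a cusp.

**Lemma 3.** *Fix a real number $k\ge1$. Suppose $g(u)=P_0(u)+b_0u_+^k+O(|u|^{k+1})$ on $[-u_1,u_1]$, where $P_0$ is a polynomial and $b_0\ne0$. Suppose also that $\lambda\ge\ell$ and $\varepsilon\lambda^{k+1}\to0$. Then there is a fixed phase $\varphi$ such that, for all large $n$ and all $\theta\in\Theta$,*
$$
\mathbb E_{P_{\theta,a}}\big[g(u)\cos(\omega u+\varphi)\big]\ge c\,\varepsilon^k\lambda^{-k-1}.
$$

Take $u_0$ from (CUSP). The function $g=1/f$ satisfies the hypothesis of Lemma 3 with $k=s$ and $b_0=-b/f_0^2$. For $\lambda$ as in the lemma and all $\theta\in\Theta$, equation (10) gives
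$$
\tau^*(P_{\theta,0})=0,\qquad \tau^*(P_{\theta,a})\ge 2\Lambda_n,\qquad \Lambda_n:=c\,a\,\varepsilon^s\lambda^{-s-1}.
$$
Suppose that an estimator has error less than $\Lambda_n$ with probability at least $2/3$, uniformly over $\mathcal M$. Apply it to the output of Proposition 2, and test whether $\hat\tau\ge\Lambda_n$. This test distinguishes amplitude $a$ from amplitude $0$ with advantage at least $1/3-o(1)$.

*Part (b).* Take $\kappa=\lceil n^{\zeta'}\rceil$ and $\lambda=6\sqrt\kappa$, where
$$
0<\zeta'<\min\Big\{\alpha,\ \frac{1-\alpha}{s+1},\ \frac{\zeta}{s+1}\Big\}.
$$
The conditions of Proposition 2 and Lemma 3 then hold. The two distributions in (CLWE) are phase samples with amplitudes $e^{-1/2}$ and $0$. For large $n$, we have $\Lambda_n\ge n^{-\zeta}(d/n)^{s/2}$. Since $n$ is polynomial in $\kappa$, a polynomial-time estimator violating the claim would give a polynomial-size distinguisher with constant advantage for infinitely many $\kappa$. This contradicts (CLWE).

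*Part (a).* Take $\kappa=\lfloor d'/4\rfloor$, $\lambda=\ell$ and $a^2=\kappa/(32n)$. Given $x$, let $\vartheta$ have density $1+2a\cos(\vartheta-\lambda\langle\xi,x\rangle)$ relative to the uniform law. This defines a phase sample with amplitude $a$.

Draw $\xi$ uniformly on the sphere, and let $\xi'$ be an independent copy. The $\chi^2$-divergence of $n$ such samples from $n$ samples with uniform phases satisfies
$$
1+\chi^2=\mathbb E\Big(1+2a^2e^{-\lambda^2(1-\langle\xi,\xi'\rangle)}\Big)^n\le\exp\Big(\frac\kappa{16}e^{-\ell^2/2}\Big)+e^{\kappa/16}\,\mathbb P\big(\langle\xi,\xi'\rangle>\tfrac12\big).
$$
The spherical cap has probability at most $e^{-\kappa/8}$, so $\chi^2\to0$ and every test has advantage $o(1)$. Since $\Lambda_n\ge c(d/n)^{(s+1)/2}\ell^{-3s-1}$, this proves the bound with the second term alone.

For the term $n^{-1/2}$, take $\theta=0$ and $Y(0)=0$. Let $Y(1)$ be an independent sign with mean $0$ or $c/\sqrt n$. The $\chi^2$-divergence between the two samples is at most $e^{c^2}-1$. For small $c$, their total variation distance is then at most $1/3$, and Le Cam's two-point bound applies. Using the larger of the two terms completes the proof. ∎

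### 5.6 Proof of Theorem 4

Put $g_0(u)=\min(1,e^{-u})$ and $u=\langle X,\beta^*\rangle$. For the logistic link,
$$
\tau^{\rm M}=\frac{\mathbb E[AYg_0(u)]-\mathbb E[(1-A)Yg_0(-u)]}{\mathbb E[Ag_0(u)]},
$$
and the denominator lies in $[\pi_{\min},1/2]$.

*Part (c).* Use Proposition 2 with $u_0=0$. By (10), the numerator under $P_{\theta,a}$ equals $a(1-\varrho)\pi_{\min}\mathbb E[g_0(u)\cos(\omega u+\varphi)]$. Since $g_0(u)=1-u_++O(u^2)$, Lemma 3 applies with $k=1$. The proof of Theorem 3(b) then goes through with $1$ in place of $s$.

*Part (a).* For both upper bounds, it suffices to estimate $\mathbb E[Bg(u)]$, where $B$ is observed, $\|B\|_{L^p}\le\sqrt p$, and $g$ is bounded and $1$-Lipschitz. Take $N=\lfloor n/4\rfloor$. For a law $Q$ of $(B,X)$, define
$$
\Psi_Q(v)=\mathbb E_Q\big[B\{g(\hat u+\langle X,v\rangle)-g(\hat u)\}\big].
$$
If $Q$ satisfies the moment bounds on $B$ and $X$, then $\Psi_Q$ is $C$-Lipschitz. Under the true law $Q^*$, the target equals $\mathbb E[Bg(\hat u)]+\Psi_{Q^*}(\delta)$. The plug-in average $\widehat{\mathbb E}[Bg(\hat u)]$ estimates the first term at rate $n^{-1/2}$, and the second term is $O_P(r)$.

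*Part (b).* It remains to estimate $\Psi_{Q^*}(\delta)$. Let $\hat Q$ be the empirical law on $I_2$. Among laws satisfying the moment bounds, choose $Q$ to minimize, within $1/n$,
$$
\sup_{\|v\|\le r\ell}|\Psi_Q(v)-\Psi_{\hat Q}(v)|.
$$
By the argument for (8), this criterion is $O_P(r^2\ell)$ at $Q^*$. Lemma 2 gives $\|\delta_1-\delta\|\le Cr^2$, so
$$
\Psi_Q(\delta_1)=\Psi_{Q^*}(\delta)+O_P(r^2\ell).
$$
Given $I_1$ and $I_2$, the $N$ vectors $\hat J^{-1}X_l\{A_l-F(\hat u(X_l))\}$, $l\in I_3$, are i.i.d. with mean $\delta_1$ and covariance at most $CI$. The following lemma, proved in Appendix A.4, uses them to estimate $\Psi_Q(\delta_1)$ and completes the proof. ∎

**Lemma 4.** *Let $Q$ and $g$ be as above. Let $\Delta_1,\dots,\Delta_N$ be i.i.d. with covariance at most $CI$ and mean $\delta_1$, where $\|\delta_1\|\le Cr$. Then some function of $(Q,\hat\beta,\Delta_{1:N})$ estimates $\Psi_Q(\delta_1)$ with root mean squared error $O(\ell\,d^{1/4}N^{-1/2})$.*

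## Appendix A: Proofs of auxiliary lemmas

### A.1 Proof of Lemma 1

Given the other vectors, the statistic is linear in $\Delta_l$, with coefficient vector $\mathbb E_Q[BX\prod_{l'\ne l}\langle X,\Delta_{l'}\rangle]$. Because $\mathbb E_Q[XX^\top]\preceq CI$, the squared norm of this vector is at most $C\,\mathbb E_Q[B^2\prod_{l'\neq l}\langle X,\Delta_{l'}\rangle^2]$. By independence, the expected conditional variance is at most $(C/N)\mathbb E_Q[B^2\rho(X)^{2k-2}]$. Summing over $l$ by the Efron–Stein inequality proves the claim. ∎

### A.2 Proof of Lemma 2

Both claims hold at level $0$. Suppose they hold at level $j$, so that $\|\delta_j\|\le Cr$. Put $t=\langle X,\delta\rangle$ and $t'=\langle X,\delta_j\rangle$. Taking expectations in (3) gives
$$
\delta_{j+1}=\delta_j+\hat J^{-1}\mathbb E\big[X\{F(\hat u+t)-F(\hat u+t')+R(X,t')\}\big].
$$
The expression in braces equals
$$
F'(\hat u)(t-t')+O\big((|t|+|t'|)\,|t-t'|+|t'|^s\big).
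$$
Since $\|I-\hat J^{-1}J\|_{\rm op}\le Cr$, we obtain $\|\delta_{j+1}-\delta\|\le Cr\|\delta_j-\delta\|+Cr^s$. This proves the bound on the mean.

For the covariance, project (3) onto a unit vector $v$. The term $\langle v,\Delta_1\rangle$ has variance at most $C/N$. We split the variance of the batch average by conditioning on $\Delta_{1:m}$.

We have $\rho(X)^2\le t'^2+C\|X\|^2/N$, so all fixed moments of $\rho(X)$ are bounded. Also $|A-F(\hat u)|\le1+C|t|$. Each summand therefore has a bounded second moment, and the expected conditional variance is at most $C/|\mathcal B|\le C'/N$.

The conditional mean is a constant plus $m$ terms of the form in Lemma 1, with $|B|\le C|\langle\hat J^{-1}v,X\rangle|$. Its variance is thus also at most $C/N$. ∎

### A.3 Proof of Lemma 3

Let $\mathsf Z$ be a standard Gaussian variable, and put $\lambda'=\omega\|\theta\|\in[\lambda,4\lambda]$. Insert the expansion of $g$, and then remove the truncation at a cost of $O(e^{-c/\varepsilon^2})$. This gives
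$$
\mathbb E[g(u)e^{\mathrm i\omega u}]=\mathbb E\big[P_0(\|\theta\|\mathsf Z)e^{\mathrm i\lambda'\mathsf Z}\big]+b_0\|\theta\|^k\,\mathbb E\big[\mathsf Z_+^ke^{\mathrm i\lambda'\mathsf Z}\big]+O(\varepsilon^{k+1}).
$$
The first term is $e^{-\lambda'^2/2}$ times a polynomial in $\lambda'$ with bounded coefficients. It is $O(\varepsilon^{k+1})$ because $\lambda\ge\ell$.

For the second term, rescale the integral and rotate the contour to the ray $\arg y=\pi/8$. On this ray $|e^{\mathrm iy}|$ decays exponentially and $\operatorname{Re}y^2\ge0$. By dominated convergence,
$$
\sqrt{2\pi}\,(\lambda')^{k+1}\,\mathbb E\big[\mathsf Z_+^ke^{\mathrm i\lambda'\mathsf Z}\big]=\int_{\arg y=\pi/8}y^ke^{\mathrm iy-y^2/(2\lambda'^2)}\,dy\ \longrightarrow\ e^{\mathrm i\pi(k+1)/2}\int_0^\infty y^ke^{-y}\,dy .
$$
Choose $\varphi$ so that $b_0e^{\mathrm i\varphi+\mathrm i\pi(k+1)/2}>0$. Multiply by $e^{\mathrm i\varphi}$ and take real parts. The error term is negligible because $\varepsilon\lambda^{k+1}\to0$. ∎

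### A.4 Proof of Lemma 4

Put $\Omega=N^{1/2}d^{-1/4}/\ell$. Convolve $g$, at scale $1/\Omega$, with a Schwartz kernel of integral one whose Fourier transform is supported in $[-1,1]$. The resulting function $g_\Omega$ satisfies $\|g-g_\Omega\|_\infty\le C/\Omega$ and $\|g_\Omega'\|_\infty\le C$. Bernstein's inequality for band-limited functions then gives $\|g_\Omega^{(j)}\|_\infty\le C\Omega^{j-1}$ for all $j\ge1$.

Let $q_x$ be the Taylor polynomial of degree $N$ of $t\mapsto g_\Omega(\hat u(x)+t)$ at zero, and put $\bar t=\langle X,\delta_1\rangle$. For $0\le j\le N$ and $k=N-j+1$, Taylor's theorem and the moment bounds give
$$
\big\|q_X^{(j)}(\bar t)-g_\Omega^{(j)}(\hat u+\bar t)\big\|_{L^4(Q)}\le C\Omega^{j-1}\big(C\Omega r/\sqrt k\big)^k\le C\,2^j\Omega^{j-1}. \tag{12}
$$
To see the last inequality, note that $\Omega^2r^2\le\sqrt d=o(N)$. If $k\ge N/2$, the $k$th power is at most one. Otherwise $j>N/2$, and the power is at most $e^{C\Omega^2r^2}\le2^j$.

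Let $\tilde q_x(t_1,\dots,t_N)$ be the unique symmetric function that is affine in each argument and equals $q_x(t)$ when all its arguments equal $t$. Our estimator is
$$
\mathbb E_Q\big[B\,\tilde q_X(\langle X,\Delta_1\rangle,\dots,\langle X,\Delta_N\rangle)\big]-\mathbb E_Q[Bg(\hat u)].
$$
By uniqueness,
$$
\tilde q_x(t_1,\dots,t_N)=\sum_{j=0}^N\frac{q_x^{(j)}(\bar t)}{j!\binom Nj}\sum_{|S|=j}\prod_{l\in S}(t_l-\bar t).
$$
The terms with $j\ge1$ have mean zero, so the bias is $O(1/\Omega)$ by (12) with $j=0$. Terms indexed by different sets $S$ are uncorrelated. With $M_j=\mathbb E_Q[Bq_X^{(j)}(\bar t)X^{\otimes j}]$, the variance is therefore at most
$$
\sum_{j=1}^N\binom Nj^{-1}\frac{C^j\|M_j\|_F^2}{(j!)^2}.
$$

For an independent copy $X'$ of $X$ under $Q$, the moment bounds give $\|\langle X,X'\rangle\|_{L^{2j}}\le2\nu^2j\sqrt d$. By the Cauchy–Schwarz inequality and (12),
$$
\|M_j\|_F^2\le\mathbb E_Q\big[B^2q_X^{(j)}(\bar t)^2\big]\,\big(\mathbb E\langle X,X'\rangle^{2j}\big)^{1/2}\le\Omega^{2j-2}\big(Cj\sqrt d\big)^j .
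$$
Since $\binom Nj\ge(N/j)^j$ and $j!\ge(j/e)^j$, the variance is at most $\Omega^{-2}\sum_{j\ge1}(C/\ell^2)^j=O(\Omega^{-2})$. ∎
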